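# A geometric analysis of the simplex method with bounded and discrete noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies how many pivots the simplex method needs on a linear program whose constraints have been perturbed at random. Polynomial bounds on the expected number are known for Gaussian and Laplace noise, but the case of bounded noise, such as uniform noise, was left open. We settle this case. Suppose the $n$ constraints are independent random vectors in the unit ball of $\mathbb R^{d+1}$ whose one-dimensional marginals have densities at most $\phi$. We show that a two-phase shadow vertex method then takes $\tilde O(d^{7/4}\sqrt{n\phi})$ pivots in expectation. A lower bound on the diameter matches the factor $\sqrt{n\phi}$. We also prove that $\log_2 n+O(1)$ random bits per coefficient are enough. For Gaussian noise of standard deviation $\sigma$, our bound becomes $\tilde O(d^{5/4}\sigma^{-1/2}+d^{3/2})$, which improves the best known bound by a factor $d^{3/2}$. The argument comes from the analysis of sparse subspace clustering: a dual point computed from part of the data is independent of the rest.

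## 1. Introduction

### 1.1. Motivation

The simplex method is fast in practice, although its standard pivot rules are exponential in the worst case. Spielman and Teng [14] explained this by showing that a version of the method takes polynomially many pivots, in expectation, once a little Gaussian noise is added to an arbitrary input. Their bound has since been improved many times [2, 8, 10, 16].

These proofs use the fact that the density of the noise changes slowly from point to point. Many sources of noise lack this property.

- *Tolerances and rounding.* Such errors are bounded, and their density may drop abruptly to zero.
- *Digital data.* Noise in the last few bits of a number has no density at all.
- *Unknown mechanisms.* We may believe that the data are imprecise without knowing the law of the errors, and the errors within one constraint may be dependent.

Dadush and Huiberts [8], who extended the theory to Laplace noise, point out that their analysis does not cover uniform noise. They ask for a smoothed analysis that handles bounded distributions. This paper supplies one.

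### 1.2. Problem formulation

We are given the linear program

$$\text{maximize }\langle c,x\rangle\quad\text{subject to}\quad Ax\le b, \tag{1.1}$$

where $A\in\mathbb R^{n\times d}$ and $n>d\ge2$. The objective $c\ne0$ is deterministic. The rows $r_j=(a_j,b_j)$ are independent, and an adversary chooses their laws. The task is to find an optimal solution, or to report that (1.1) is infeasible or unbounded. The cost is the expected number of pivots.

Throughout, $L=\log n$, $\|\cdot\|$ is the Euclidean norm, and $C$ is a numerical constant that may change from line to line.

### 1.3. Methods and contributions

#### 1.3.1. Methods

The *shadow path from $Z$ to $c$* on a polytope consists of the vertices that maximize $\langle Z+\lambda c,x\rangle$ as $\lambda$ grows from $0$ to $\infty$. The shadow vertex rule follows this path one pivot at a time. As in [2], we draw $Z$ at random. To find a starting vertex, we add one artificial variable and enclose the problem in a large random box.

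> **Algorithm 1** (Two-phase shadow vertex method)
>
> 1. Draw the following independently:
>    - a column $e\in\mathbb R^n$, with the law given in Section 1.4.1;
>    - a uniformly random orthonormal basis $o_1,\dots,o_{d+1}$ of $\mathbb R^{d+1}$;
>    - $2d+2$ numbers $f_k^\pm$, each equal to $1$ plus a standard exponential variable;
>    - a centered isotropic Gaussian vector $\hat Z=(Z,Z')\in\mathbb R^d\times\mathbb R$.
>
>    Let $(\xi,\tau)$ maximize $\hat Z$ over the box $\mathcal B=\{y:-f_k^-\le\langle o_k,y\rangle\le f_k^+\text{ for all }k\}$. Repeat this step until $\tau>0$ and $A\xi<\tau e$.
> 2. Put $\hat P=\{(x,t)\in M\mathcal B: Ax-te\le b\}$. Starting at $M(\xi,\tau)$, follow the shadow path from $\hat Z$ to $(0,-1)$ until $t=0$. If the path ends with $t>0$, report infeasibility.
> 3. Put $P=\{x:(x,0)\in\hat P\}$. From the point reached, follow the shadow path from $Z$ to $c$ on $P$. If the final value grows with $M$, report unboundedness. Otherwise return the final vertex.

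Here $M$ is a symbolic large number, as in the textbook big-$M$ method. For discrete data we also break ties by replacing $b$ with $b+\varepsilon w$, where $w$ is uniform on $[0,1]^n$ and $\varepsilon>0$ is a symbolic small number.

Our analysis starts from an idea of Soltanolkotabi and Candès [13]. To show that an $\ell_1$ problem ignores the points outside a given subspace, they compute its dual solution without those points. The resulting *dual point* is independent of the omitted points, so each remaining constraint becomes a statement about one scalar random variable. We apply this idea to a whole simplex path, computed with one constraint omitted.

#### 1.3.2. Our contributions

- *Bounded noise.* The expected number of pivots is polynomial whenever the rows have bounded marginal densities. The densities need not be continuous, and the entries of a row need not be independent.
- *Discrete noise.* Logarithmically many random bits per coefficient suffice.
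- *Sharp dependence on $n$ and on the noise.* A planar example shows that the factor $\sqrt{n\phi}$ is necessary.
- *Gaussian noise.* In the classical model, the exponent of $d$ drops from $11/4$ to $5/4$.

### 1.4. Models and typical results

#### 1.4.1. Models

We consider three models. In each, the entries of the artificial column $e$ are independent.

- *Bounded density model.* We have $\|r_j\|\le1$, and for every unit vector $u$ the variable $\langle r_j,u\rangle$ has a density bounded by $\phi\ge1$. The algorithm takes $e_j$ uniform on $[4\sqrt L,4\sqrt L+1]$ and needs no knowledge of the noise.
- *Discrete model.* The adversary chooses integer data $(\bar A,\bar b,c)$ and an integer step $\Delta\ge1$. Then $(A,b)=(\bar A,\bar b)+\Delta U$, where the entries of $U$ are independent and uniform on $\{1,\dots,K\}$. Let $H$ bound the norms of $c$ and of all possible rows. The relative size of the noise is $\sigma=K\Delta/H$. The algorithm takes $e_j$ uniform on $\lceil4\sqrt LH\rceil+\Delta\{1,\dots,K\}$.
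- *Gaussian model.* We have $r_j\sim\mathcal N(\bar r_j,\sigma^2I)$ with $\|\bar r_j\|\le1$ and $0<\sigma\le1$. The algorithm scales the data down, if necessary, so that $\sigma\le\sigma_0:=1/(6\sqrt{dL})$. It then takes $e_j\sim\mathcal N(6\sqrt L,\sigma^2)$.

In all three models, Algorithm 1 solves (1.1) with probability one.

#### 1.4.2. Bounded and discrete noise

**Theorem 1.1.** *In the bounded density model, the expected number of pivots of Algorithm 1 is at most*

$$C\,d^{7/4}\sqrt{n\phi}\,\sqrt{\log n}\,\log(n\phi).$$

For example, take rows of norm at most one and add independent noise, uniform on $[-\sigma,\sigma]$, to each entry, where $\sigma\le(d+1)^{-1/2}$. After halving the rows, the model applies with $\phi=\sqrt2/\sigma$ by Lemma 5.1. The bound is then $\tilde O(d^{7/4}\sqrt{n/\sigma})$.

**Theorem 1.2.** *There is a numerical constant $C_0$ such that in the discrete model with $K\ge C_0n$, the expected number of pivots is at most*

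$$C\,d^{7/4}\sqrt{n/\sigma}\,\sqrt{\log n}\,\log(nH).$$

#### 1.4.3. Gaussian noise

**Theorem 1.3.** *In the Gaussian model, the expected number of pivots is at most*

$$C\left(d^{5/4}\sigma^{-1/2}(\log n)^{3/4}\log(n/\sigma)+d^{3/2}\log^2n\right).$$

## 2. Main results

The three theorems follow from one estimate on shadow paths, which applies to both phases of the algorithm.

### 2.1. The length of a shadow path

**Definition 2.1** (Fenced program). Let $d\ge2$, $n\ge\max(d,3)$ and $M\ge1$. A fenced program consists of a unit vector $c\in\mathbb R^d$ and the following mutually independent objects.

1. At most $n$ independent *data rows* $r_j=(a_j,b_j)$. We require $\mathbb E\max_j\|a_j\|^2\le4$, and that $b_j-\langle a_j,x\rangle$ has no atoms for any fixed $x$.
2. A set of $m\le2d+2$ *fence rows* $(p_k,Mf_k)$. The normals obey $\|p_k\|\le1$, and their joint law is invariant under the orthogonal group. The variables $f_k-1$ are independent standard exponentials, independent of the normals. Every $x$ satisfying the fence constraints must obey $\|x\|\le M\|f\|$.
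3. A vector $Z\sim\mathcal N(0,I/d)$.

A *subprogram* is obtained by deleting a fixed, possibly empty, set of data rows.

When the distinction does not matter, we write $(a_j,b_j)$ for a row of either kind. Its *slack* at $x$ is $b_j-\langle a_j,x\rangle$. A *basis* $B$ is a set of $d$ rows with linearly independent normals, and $x_B$ is the point where these rows are tight. A basis is *feasible* if $x_B$ satisfies all the rows, and *free* if it contains no fence row. There are at most $(4n)^d\le n^{3d}$ bases.

**Definition 2.2** (Path and reach). For $0<\Lambda\le\infty$, a basis is *on the path* if it is feasible and $Z+\lambda c\in\operatorname{cone}(a_j:j\in B)$ for some finite $\lambda\in[0,\Lambda]$. Let $N(\Lambda)$ be the number of such bases, and let $N^*(\Lambda)$ be the maximum of $\mathbb EN(\Lambda)$ over all subprograms.

The *reach* $R$ is the least number $R\ge1$ such that $|\langle q,x_B\rangle|\le R$ for every free feasible basis $B$ and every unit vector $q\in\operatorname{cone}(a_j:j\in B)$.

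**Definition 2.3** (Clearance). A basis $B$ is *$\delta$-clear* if every data row outside $B$ has slack at least $\delta\sqrt{1+\|x_B\|^2}$ at $x_B$. The program has *clearance* $\delta$ if, for every $\Lambda$ and every subprogram, the expected number of bases on the path that are not $\delta$-clear is at most $N^*(\Lambda)/50$.

**Theorem 2.4.** *Suppose a fenced program has clearance $\delta\le d^{-3/2}$, and $\mathbb E\log R\le\ell$ in every subprogram. Then for $2\le\Lambda<\infty$,*

$$\mathbb EN(\Lambda)\le C\,d^{3/4}L^{1/4}\delta^{-1/2}\big(\ell+\log(n\Lambda/\delta)\big). \tag{2.1}$$

The bound does not depend on $M$. Apart from logarithms, the noise enters only through $\delta$, which we estimate next.

**Theorem 2.5.**

*(a) If $\mathbb P\{|\langle r_j,u\rangle|\le\delta\}\le1/(50n)$ for every data row and every unit vector $u$, then the program has clearance $\delta$.*

*(b) If the data rows are Gaussian with covariance $\sigma^2I$, then the program has clearance $10^{-4}\sigma/(d\sqrt L)$.*

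Part (a) asks for anticoncentration at a single scale. This is why it applies to discrete noise.

### 2.2. A lower bound

With Gaussian noise, the number of constraints enters only through logarithms. With general noise, a power of $n$ is necessary.

**Theorem 2.6.** *There are numerical constants $c_1>0$ and $n_0$ with the following property. For $n\ge n_0$ and $3\le\phi\le n$, there is an instance of the bounded density model with $d=2$ for which, with probability at least $1/2$, the feasible set is a bounded polygon and every edge path from the minimizer of $c$ to its maximizer has at least $c_1\sqrt{n\phi}$ edges.*

On these instances no pivot rule started at the minimizer can beat $\sqrt{n\phi}$. This is the notion of optimality used in [2].

## 3. Discussion and comparison with other work

### 3.1. Non-Gaussian noise

The analysis in [8] covers log-Lipschitz densities with suitable tails, and such densities are positive everywhere. To our knowledge, Theorems 1.1 and 1.2 are the first polynomial bounds on the expected number of pivots when an arbitrary program is perturbed by bounded or discrete noise.

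Uniform noise is close in total variation to uniform noise plus a tiny Gaussian. The Gaussian theory therefore gives it a polynomial bound with high probability. That argument leaves an exceptional event of only polynomially small probability, so it does not bound the expectation. It also does not apply to general bounded densities or to discrete laws.

Kelner and Spielman [11], and Bach, Black, Huiberts and Kafer [1], let the algorithm perturb the right-hand side. Their path bounds depend on the size or shape of the feasible region, whereas ours do not. We borrow exponential right-hand sides from [11] for the fence.

Adversarial bounded densities, together with arguments that expose one random coefficient last, were used in discrete optimization by Beier and Vöcking [4]. Tao and Vu [15] studied condition numbers under discrete noise.

### 3.2. Gaussian noise

The table lists the leading terms for small $\sigma$.

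| Source | Expected number of pivots |
|---|---|
| Spielman and Teng [14] | $\tilde O(d^{55}n^{86}\sigma^{-30})$ |
| Vershynin [16] | $O(d^3\sigma^{-4}L^3)$ |
| Dadush and Huiberts [8] | $O(d^2\sigma^{-2}L^{1/2})$ |
| Huiberts, Lee and Zhang [10] | $O(d^{13/4}\sigma^{-3/2}L^{5/4})$ |
| Bach and Huiberts [2] | $O(d^{11/4}\sigma^{-1/2}L^{7/4})$ |
| Theorem 1.3 | $O(d^{5/4}\sigma^{-1/2}L^{3/4}\log(n/\sigma))$ |

The additive term in [2] is $d^3L^2$. When $1/\sigma$ is polynomial in $n$, we thus gain a factor $d^{3/2}$ in both terms. We gain at least $d^{1/2}$ for every $\sigma$: either $\log(n/\sigma)\le15dL$, or the trivial bound of $n^{7d}$ pivots is already below $\sigma^{-1/2}$. Our additive term has the same power of $d$ as Borgwardt's asymptotic average-case shadow size $\Theta(d^{3/2}\sqrt{\log n})$ [5].

The closest earlier work is [2], and we follow its plan. Most bases have large multipliers and large slacks, and such bases force the shadow to bend. Within this plan:

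- shifting a random objective to obtain large multipliers is due to [1, 2];
- the trade-off between lengths and angles is due to [10];
- the logarithmic scale for $\lambda$ goes back to [7];
- restarting a random first phase goes back to [16].

Our main new ingredient is the treatment of the slacks in Theorem 2.5. Part (b) also uses the sampling technique of Clarkson and Shor [6].

### 3.3. Limitations

We do not claim that our exponents of $d$ are optimal. Our models do not include perturbations that preserve the zeros of $A$, or noise with a single random bit per entry.

## 4. Geometric perspective on clearance

### 4.1. Linear programming theory

The polytope of a fenced program is almost surely empty or simple. Indeed, for any basis $B$ and any row $j\notin B$, the slack of row $j$ at $x_B$ vanishes with probability zero.

Almost surely, too, $Z$ lies in no subspace spanned by $d-1$ normals, or by $c$ and $d-2$ normals. The same holds for $Z+\Lambda c$. The line $Z+\lambda c$ therefore crosses the walls of the normal fan transversally and one at a time.

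For finite $\Lambda$ and a nonempty polytope, we can thus list the bases on the path as $B_1,\dots,B_N$, with vertices $x_1,\dots,x_N$. There are breakpoints $0=\lambda_0<\dots<\lambda_N=\Lambda$ such that $x_i$ is optimal for $\lambda\in[\lambda_{i-1},\lambda_i]$. Consecutive bases differ by one pivot.

The *multipliers* of a basis $B$ are defined by $Z+\lambda c=\sum_{j\in B}y_j(\lambda)a_j$. For every $x$,

$$\langle Z+\lambda c,\;x_B-x\rangle=\sum_{j\in B}y_j(\lambda)\,\big(b_j-\langle a_j,x\rangle\big). \tag{4.1}$$

So the gap in objective value between adjacent vertices is a multiplier times a slack. The random objective will make the first factor large, and the noise the second.

### 4.2. Vertices as dual points

The dual point of [13] maximizes a linear form over a polytope cut out by data points. Each vertex on our path is an object of this kind. If we delete a row that is not tight at the vertex, the vertex stays feasible and keeps its multipliers, so it stays on the path.

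Hence every vertex of the path that row $j$ nearly touches appears on a list computed without row $j$. This list is another shadow path. We may therefore take a union bound over a path, rather than over all bases.

In [13], the norm of a dual point is bounded by the reciprocal of an inradius. We need a variant that also covers unbounded programs.

**Lemma 4.1.** *Let $\beta=\max_j|b_j|$ and $Q=\operatorname{conv}(a_j)$, where $j$ runs over the data rows. Let $\rho>0$ be the distance from the origin to the boundary of $Q$. Then $R\le\max(1,\beta/\rho)$.*

*Proof.* Let $B$ be a free feasible basis, and let $q=\sum_{j\in B}y_ja_j$ be a unit vector with $y\ge0$. Suppose $V=|\langle q,x_B\rangle|>0$. Then $\|x_B\|\ge V$ and $V=|\sum y_jb_j|\le\beta\sum y_j$.

If the origin is interior to $Q$, then $Q$ contains the centered ball of radius $\rho$. Hence $\rho\le\max_j\langle a_j,x_B\rangle/\|x_B\|\le\beta/V$.

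Otherwise $\rho$ is the distance from the origin to $Q$. Since $q/\sum y_j\in Q$, we again get $\rho\le\beta/V$. ∎

## 5. Background on small ball probabilities

The first result, from [12], rests on earlier inequalities of Rogozin and Ball.

**Lemma 5.1** ([12]). *Let $X$ have independent coordinates, and let $u$ be a unit vector.*

*(i) If each coordinate has a density bounded by $\phi$, then $\langle X,u\rangle$ has a density bounded by $\sqrt2\,\phi$.*

*(ii) If each coordinate gives mass at most $p$ to every closed interval of radius $t$, then $\langle X,u\rangle$ gives mass at most $Cp$ to every such interval.*

Ball [3] proved that a convex body in $\mathbb R^d$ has Gaussian surface area at most $4d^{1/4}$. Integrating over inner and outer parallel bodies gives the next lemma. It was applied to linear programming in [9].

**Lemma 5.2** ([3]). *A standard Gaussian vector in $\mathbb R^d$ lies within distance $t$ of the boundary of a fixed convex set with probability at most $8d^{1/4}t$.*

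Finally, we collect some elementary facts. Below, $\Phi$ is the standard normal distribution function.

**Lemma 5.3.**

*(i) For all $z$, we have $\Phi'(z)/(1-\Phi(z))\le1+|z|$.*

*(ii) For all $z$, we have $\Phi'(z)/\Phi(z)\le5\sqrt L\,\psi(z)+1/n$, where $\psi=-\log\Phi$.*

*(iii) For all $t$, we have $\mathbb P\{\chi^2_d\ge t\}\le2^{d/2}e^{-t/4}$.*

*(iv) Let $X,X'$ be Gaussian vectors with covariance $\sigma^2I$ whose means are at distance at most $\sigma/(10\sqrt{dL})$. If $0\le F\le n^{3d}$, then $\mathbb EF(X)\le2\,\mathbb EF(X')+1$.*

*Proof.* Part (i) is the usual bound on the Mills ratio. Part (iii) follows from $\mathbb Ee^{\chi_d^2/4}=2^{d/2}$.

For (ii) there are three ranges.

- If $z\le0$, the ratio is at most $1+|z|\le2\log2+z^2\le2\psi(z)$.
- If $0\le z\le\sqrt{2L}$, it is at most $2(1+z)(1-\Phi(z))\le5\sqrt L\,\psi(z)$.
- If $z\ge\sqrt{2L}$, it is at most $2\Phi'(z)\le1/n$.

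For (iv), let $s\sigma$ be the distance between the means. The likelihood ratio of $X'$ to $X$, evaluated at $X$, is $e^{sg-s^2/2}$ with $g$ standard normal. It exceeds $1/2$ when $g\ge-3\sqrt{dL}$, and this fails with probability at most $n^{-3d}$. ∎

## 6. Proofs

### 6.1. Proof of Theorem 2.5

Fix $\Lambda$ and a subprogram, and write $N^*=N^*(\Lambda)$. For a basis $B$, put

$$u_B=(-x_B,1)/\sqrt{1+\|x_B\|^2}.$$

Then $B$ is $\delta$-clear exactly when $\langle r_j,u_B\rangle\ge\delta$ for all data rows $j\notin B$.

#### 6.1.1. Proof of part (a)

Let $\mathcal P_j$ be the set of bases on the path after data row $j$ is deleted. This set and its vertices are independent of $r_j$, and $\mathbb E|\mathcal P_j|\le N^*$.

Suppose $B$ is on the path and is not $\delta$-clear. Then $0\le\langle r_j,u_B\rangle<\delta$ for some data row $j\notin B$, and $B\in\mathcal P_j$ by Section 4.2. The expected number of such bases is therefore at most

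$$\sum_j\mathbb E\sum_{B\in\mathcal P_j}\mathbf 1\{|\langle r_j,u_B\rangle|\le\delta\}\le\sum_j\frac{\mathbb E|\mathcal P_j|}{50n}\le\frac{N^*}{50}.\qquad∎$$

#### 6.1.2. Proof of part (b)

For a set $B$ of $d$ rows, condition on $Z$, on the fence and on the rows in $B$. This determines the following event $E_B$: the set $B$ is a basis, its cone contains $Z+\lambda c$ for some $\lambda\in[0,\Lambda]$, and $x_B$ satisfies the fence rows.

On $E_B$, the variables $\langle r_j,u_B\rangle/\sigma$ for data rows $j\notin B$ are conditionally independent normals, with variance one and some means $z_j$. Put

$$q_B(s)=\prod_{j\notin B}\Phi(z_j-s).$$

This is the conditional probability that $B$ is on the path and is $s\sigma$-clear.

We first discard the bases for which $q_B(0)$ is tiny. Keep each data row independently with probability $1/2$. On $E_B$, the conditional probability that $B$ is on the path of the resulting subprogram is at least

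$$2^{-d}\prod_{j\notin B}\frac{1+\Phi(z_j)}2\ge2^{-d}\sqrt{q_B(0)}.$$

Hence $\sum_B\mathbb E[\mathbf 1_{E_B}\sqrt{q_B(0)}]\le2^dN^*$. It follows that

$$\sum_B\mathbb E\big[\mathbf 1_{E_B}\,q_B(0)\,\mathbf 1\{q_B(0)\le e^{-10d}\}\big]\le(2e^{-5})^dN^*\le N^*/100.$$

Now suppose $q_B(0)>e^{-10d}$, and put $G(s)=1-\log q_B(s)$. By Lemma 5.3(ii), $G'\le5\sqrt L\,G$. For $s=10^{-4}/(d\sqrt L)$ this gives

$$G(s)-G(0)\le(10d+1)\big(e^{5\sqrt Ls}-1\big)\le0.01.$$

Thus $q_B(0)-q_B(s)\le q_B(0)/100$. Summing over $B$, these bases contribute at most another $N^*/100$. ∎

### 6.2. Proof of Theorem 2.4

We may work with a subprogram that attains $N^*$. Write $N=N(\Lambda)$, so that $\mathbb EN=N^*$. Define

$$D=1+\max_j\big(\|a_j\|+\sqrt d\,|\langle Z,a_j\rangle|\big),$$

where the maximum is over all rows. Also put

$$\mu=\frac1{400\,d^{3/2}D},\qquad\delta_*=\min\Big(\frac\delta2,\frac1{200\,m\|f\|}\Big),\qquad\eta=\frac{\mu\delta_*}{1+\|Z\|}.$$

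Call a basis $B$ on the path *good* if it has both of these properties:

- every row outside $B$ has slack at least $\delta_*(1+\|x_B\|)$ at $x_B$;
- for some $\lambda\in[0,\Lambda]$, all the multipliers of $B$ are at least $\mu$.

Let $\mathcal G$ be the set of indices $i<N$ for which $B_i$ and $B_{i+1}$ are both good. The proof has two steps.

*Step 1:* The expected number of bases on the path that are not good is at most $0.04\,\mathbb EN$.

*Step 2:* With $S=(1+\Lambda)^2R/\eta$, we have almost surely

$$|\mathcal G|\le C\log\Lambda+C\sqrt{\eta^{-1}\,\log\Lambda\cdot\log\big(S(1+\|f\|)\big)}. \tag{6.1}$$

These steps imply the theorem as follows. Each basis that is not good excludes at most two indices from $\mathcal G$. So step 1 gives $0.92\,\mathbb EN\le1+\mathbb E|\mathcal G|$.

Given the rows, $\sqrt d\langle Z,a_j\rangle$ is normal with variance $\|a_j\|^2$. There are at most $4n$ rows, so $\mathbb ED^2\le CL$. Moreover, $f$ is independent of $(D,Z)$, and $\mathbb E\|f\|\le C\sqrt d$. Since $\delta\le d^{-3/2}$, we obtain

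$$\mathbb E\,\eta^{-1}\le C\,d^{3/2}\sqrt L/\delta.$$

Jensen's inequality then gives $\mathbb E\log(S(1+\|f\|))\le\ell+C\log(n\Lambda/\delta)$. Taking expectations in (6.1) and applying the Cauchy–Schwarz inequality proves (2.1).

#### 6.2.1. Proof of step 1

*Data rows.* A $\delta$-clear basis has the required slack in the data rows. By the clearance assumption, the other bases contribute at most $0.02\,\mathbb EN$.

*Fence rows.* Fix $B$, and condition on everything except the $f_k$ with $k\notin B$. The event that $B$ is on the path depends on these variables only through the inequalities $Mf_k\ge\langle p_k,x_B\rangle$. For all $t$ and all $s\ge0$,

$$\mathbb P\{f_k\ge t+s\mid f_k\ge t\}\ge e^{-s}.$$

So, given that $B$ is on the path, all these slacks are at least $M/(100m)$ with probability at least $0.99$. This suffices, because $1+\|x_B\|\le2M\|f\|$.

*Multipliers.* Condition on all the rows, and fix a feasible basis $B$. It is on the path exactly when $Z$ lies in the closed convex set

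$$\mathcal K=\operatorname{cone}(a_j:j\in B)-[0,\Lambda]\,c.$$

This set is stable under adding nonnegative multiples of $v=\sum_{j\in B}a_j$. Condition further on the component of $Z$ orthogonal to $v$. The variable $\zeta=\sqrt d\langle Z,v\rangle/\|v\|$ is standard normal, and the event $Z\in\mathcal K$ reads $\zeta\ge\zeta_0$ for some finite $\zeta_0$.

Suppose $0\le\zeta-\zeta_0<1/(400(1+|\zeta|))$. Then $\zeta-\zeta_0<1/(200(1+|\zeta_0|))$. By Lemma 5.3(i), the probability of this event given $\zeta\ge\zeta_0$ is at most

$$\frac{2+|\zeta_0|}{200(1+|\zeta_0|)}\le0.01.$$

Outside this event, $Z-\mu'v\in\mathcal K$, where

$$\mu'=\frac1{400(1+|\zeta|)\sqrt d\,\|v\|}=\frac1{400\big(\sqrt d\,\|v\|+d\,|\langle Z,v\rangle|\big)}\ge\mu.$$

Adding back $\mu'v$ raises every multiplier by $\mu'$. The three contributions sum to $0.04\,\mathbb EN$. ∎

#### 6.2.2. Proof of step 2

Put

$$s_i=\frac{\langle c-Z,x_i\rangle}{1+\|Z\|},\qquad\kappa_i=\frac{s_{i+1}-s_i}{2+\|x_i\|+\|x_{i+1}\|},\qquad\omega_i=\frac{\lambda_{i+1}-\lambda_{i-1}}{1+\lambda_i}.$$

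In the variable $t=\lambda/(1+\lambda)$, the $s_i$ are the successive slopes of the convex function

$$h(t)=\max_{x\text{ feasible}}\ \frac{\langle(1-t)Z+tc,\,x\rangle}{1+\|Z\|}.$$

In particular $s_i$ is nondecreasing in $i$. Also $|s_i|\le\|x_i\|$, so $0\le\kappa_i\le1$.

**Lemma 6.1.** *Every $i\in\mathcal G$ obeys $\omega_i\kappa_i\ge\eta$.*

*Proof.* Both $x_i$ and $x_{i+1}$ are optimal at $\lambda_i$, so

$$\langle Z+\lambda_ic,\;x_{i+1}-x_i\rangle=0. \tag{6.2}$$

Choose $\lambda$ at which all multipliers of $B_{i+1}$ are at least $\mu$. Then $\lambda\in[\lambda_i,\lambda_{i+1}]$. Apply (4.1) to $B_{i+1}$ with $x=x_i$. Every term on the right is nonnegative, and some row of $B_{i+1}$ lies outside $B_i$. Together with (6.2), this gives

$$(\lambda_{i+1}-\lambda_i)\langle c,x_{i+1}-x_i\rangle\ge\mu\delta_*(1+\|x_i\|).$$

Exchanging the roles of the two bases gives

$$(\lambda_i-\lambda_{i-1})\langle c,x_{i+1}-x_i\rangle\ge\mu\delta_*(1+\|x_{i+1}\|).$$

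Add these inequalities. By (6.2), $(1+\lambda_i)\langle c,x_{i+1}-x_i\rangle=(1+\|Z\|)(s_{i+1}-s_i)$, and the claim follows. ∎

Since $1+\omega_i\le(1+\lambda_{i+1})/(1+\lambda_{i-1})$, we have $\sum_i\log(1+\omega_i)\le2\log(1+\Lambda)$. Therefore

$$\sum_i\min(1,\omega_i)\le3\log(1+\Lambda). \tag{6.3}$$

In particular, at most $3\log(1+\Lambda)$ indices have $\omega_i\ge1$. We place each remaining index of $\mathcal G$ in the first of the following classes that applies to it.

1. *One of $B_i,B_{i+1}$ is not free.* The corresponding vertex has norm at least $M$. Hence $\kappa_i\le\int_{s_i}^{s_{i+1}}2\,ds/(M+|s|)$. All slopes lie in $[-M\|f\|,M\|f\|]$, so these $\kappa_i$ sum to at most $4\log(1+\|f\|)$.

2. *Both $|s_i|$ and $|s_{i+1}|$ are at most $S$.* Here $\kappa_i\le\int_{s_i}^{s_{i+1}}ds/(1+|s|)$, so these $\kappa_i$ sum to at most $2\log(1+S)$.

3. *Exactly one of $|s_i|,|s_{i+1}|$ exceeds $S$.* By monotonicity, there are at most two such indices.

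4. *Both $|s_i|$ and $|s_{i+1}|$ exceed $S$.* On the interval of a free basis we have $|h|\le R$. The function $h$ decreases and then increases. Hence the intervals of free bases with slope above $S$ in absolute value have total length at most $4R/S$ in the variable $t$. Their total length in $\lambda$ is at most $(1+\Lambda)^2\cdot4R/S=4\eta$. So the $\omega_i$ in this class sum to at most $8\eta$. Each is at least $\eta$ by Lemma 6.1, and thus there are at most eight.

Let $J$ be the union of the first two classes. Lemma 6.1, the Cauchy–Schwarz inequality and (6.3) give

$$|J|\sqrt\eta\le\sum_{i\in J}\sqrt{\omega_i\kappa_i}\le\sqrt{3\log(1+\Lambda)}\,\sqrt{4\log(1+\|f\|)+2\log(1+S)}.$$

This proves (6.1). ∎

### 6.3. From paths to Algorithm 1

Positive scalings of a row, of $c$ or of $Z$ do not change a complete shadow path. We may thus take $\|c\|=1$, and in the discrete model we divide the rows and $e$ by $H$.

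Every comparison made by the algorithm is between affine functions of $M$ and $\varepsilon$. The symbolic run therefore agrees with the run for $(M,\varepsilon)=(k,1/k)$ once $k$ is large.

*Correctness.* The acceptance test in step 1 makes $M(\xi,\tau)$ feasible for large $M$. This point is then the maximizer of $\hat Z$ on $\hat P$.

Suppose the first path ends with $t>0$. Then $P$ is empty for all large $M$. As $M\mathcal B$ contains the centered ball of radius $M$, the program is infeasible.

Otherwise some edge of the path meets $t=0$ at a point $(x_0,0)$. This point maximizes $\hat Z+\lambda(0,-1)$ over $\hat P$ for some $\lambda$. Hence $x_0$ maximizes $Z$ over $P$. The maximizer is almost surely unique, so $x_0$ is the first vertex of the second path, and the $d$ rows tight on the edge form its basis.

The last basis of the second path is optimal for $c$ on $P$ for all large $M$ and small $\varepsilon$. By continuity it is also optimal for $\varepsilon=0$. Its value is affine and nondecreasing in $M$. If the value grows, then (1.1) is unbounded. If it is constant, then the vertex is optimal for (1.1), because the sets $P$ exhaust the feasible region.

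*Cost.* Let $N_{\rm I}$ and $N_{\rm II}$ count the bases on the complete paths on $\hat P$ and on $P$. Both are taken for a single draw in step 1, with no acceptance test.

**Lemma 6.2.** *Let $T$ be the number of pivots. Then*

$$\mathbb E\big[T\,\mathbf 1\{\max\nolimits_j\|a_j\|\le2\}\big]\le15\sup_{M\ge1,\ 0<\varepsilon\le1}\mathbb E[N_{\rm I}+N_{\rm II}].$$

*Proof.* Fix data with $\max_j\|a_j\|\le2$. By rotation invariance, the direction of $(\xi,\tau)$ is uniform and independent of $e$. To compute the acceptance probability, we may therefore take $(\xi,\tau)$ to be standard Gaussian.

The three events

$$\tau\ge1,\qquad\max_j\langle a_j,\xi\rangle<4\sqrt L,\qquad\min_je_j\ge4\sqrt L$$

are independent, and together they imply acceptance. Their probabilities are at least $0.158$, $1-1/n$ and $1-1/n$. The product exceeds $1/15$.

Conditioning on acceptance thus multiplies the expectation of a nonnegative variable by at most $15$. Fatou's lemma, applied as $k\to\infty$, completes the proof. ∎

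Both paths belong to fenced programs. For $\hat P$, the dimension is $d+1\le n$ and the fence normals are $\pm o_k$. For $P$, the dimension is $d$ and the fence normals are the first $d$ coordinates of $\pm o_k$. The remaining proofs bound $\mathbb EN(\infty)$ for a fenced program in each model, and check that the lifted rows $(a_j,-e_j,b_j)$ obey the same model.

### 6.4. Proof of Theorems 1.1 and 1.2

Consider a fenced program whose data rows follow either model. Put $\Gamma=8\phi$ in the bounded density model and $\Gamma=H$ in the discrete model. There are three steps.

*Step 1:* The program has clearance $\delta=1/(100n\phi)$, respectively $\delta=\sigma/(C_0n)$, and $\delta\le d^{-3/2}$.

*Step 2:* In every subprogram, $\mathbb E\log R\le Cd\log(n\Gamma)$.

*Step 3:* For $\Lambda=(n\Gamma)^{14d}$, we have $\mathbb EN(\infty)\le\mathbb EN(\Lambda)+1$.

With these steps, Theorem 2.4 yields

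$$\mathbb EN(\infty)\le C\,d^{7/4}L^{1/4}\delta^{-1/2}\log(n\Gamma). \tag{6.4}$$

This bounds $\mathbb EN_{\rm II}$. To bound $\mathbb EN_{\rm I}$, consider the lifted rows.

In the bounded density model they have norm at most $6\sqrt L$. Their marginal densities are at most $\sqrt2\phi$, because a unit vector has norm at least $1/\sqrt2$ on either the coordinates of $r_j$ or the coordinate of $e_j$. After scaling, the model holds with $9\sqrt L\phi$ in place of $\phi$.

In the discrete model, the lifted rows obey the model with $9\sqrt LH$ in place of $H$.

In both cases the right side of (6.4) grows by a factor of at most $CL^{1/4}$. Lemma 6.2 now gives the two theorems.

#### 6.4.1. Proof of step 1

In the bounded density model, Theorem 2.5(a) applies directly. Some coordinate of $r_j$ has second moment at most $1/d$. It then lies in $[-2/\sqrt d,2/\sqrt d]$ with probability at least $3/4$. Thus $\phi\ge3\sqrt d/16$, which gives $\delta\le d^{-3/2}$.

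In the discrete model, before normalization, each entry gives mass at most $3/(C_0n)$ to any interval of radius $K\Delta/(C_0n)=\delta H$. For $C_0$ large, Lemma 5.1(ii) gives the hypothesis of Theorem 2.5(a). The independent tie-breaking term does not increase this concentration.

Finally, two possible rows are at distance $\Delta(K-1)\sqrt{d+1}$, which is at most $2H$. Hence $\sigma\le4/\sqrt d$ and $\delta\le d^{-3/2}$. ∎

#### 6.4.2. Proof of step 2

It suffices to bound $\|x_B\|$ for free bases. In the discrete model, Cramer's rule and Hadamard's inequality give $\|x_B\|\le\sqrt d\,(2H)^d$.

In the bounded density model, the distance from $a_j$ to any proper subspace independent of $a_j$ obeys

$$\mathbb P\{\operatorname{dist}\le t\}\le2\phi t. \tag{6.5}$$

The columns of $A_B^{-1}$ have norms $1/\operatorname{dist}(a_j,\operatorname{span}(a_k:k\in B\setminus j))$. Since $|b_j|\le1$, we get $\mathbb P\{\|x_B\|>t\}\le2d^2\phi/t$. A union bound gives $\mathbb P\{R>t\}\le2n^dd^2\phi/t$ for $t\ge1$. Integrating this tail proves the claim. ∎

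#### 6.4.3. Proof of step 3

A pivot at $\lambda$ moves along a unit vector $v$ orthogonal to a set $J$ of $d-1$ independent normals, and $\langle Z+\lambda c,v\rangle=0$. Almost surely $\langle Z,v\rangle\ne0$. Therefore $\langle c,v\rangle\neq0$ and $\lambda\le\|Z\|/|\langle c,v\rangle|$.

Fix $J$. Let $V$ be the orthogonal complement of the data normals in $J$, and let $\gamma$ be the length of the projection of $c$ onto $V$. No pivot can occur along $v$ if $\gamma=0$.

The law of the fence is invariant under the orthogonal maps that fix $V^\perp$. So, given the data, the line spanned by $v$ is uniformly distributed in $V$. Thus $|\langle c,v\rangle|=\gamma Y$, where $Y$ is the absolute value of one coordinate of a uniform unit vector in $V$. From $\mathbb P\{Y\le t\}\le\sqrt d\,t$ we get $\mathbb EY^{-1/2}\le2d^{1/4}$.

We claim that

$$\mathbb E\big[\gamma^{-1/2}\mathbf 1\{\gamma>0\}\big]\le\Gamma^{d/2}.$$

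Indeed, $\gamma$ is the volume of the parallelepiped spanned by $c$ and the data normals in $J$, divided by the volume spanned by these normals alone.

- In the discrete model, Gram determinants of the unnormalized vectors are integers. So $\gamma>0$ implies $\gamma\ge H^{-d}$.
- In the bounded density model, the denominator is at most one. The numerator is a product of at most $d-1$ distances, each from a normal to the span of $c$ and the preceding normals. By (6.5), each has conditional moment of order $-1/2$ at most $\sqrt{8\phi}$.

This proves the claim. Let $\lambda_{\max}$ be the parameter of the last pivot. Summing over $J$ gives

$$\mathbb E\lambda_{\max}^{1/2}\le2d^{1/4}n^{3d}\,\Gamma^{d/2}.$$

Markov's inequality yields $\mathbb P\{\lambda_{\max}\ge\Lambda\}\le n^{-3d}$. Since $N(\infty)\le n^{3d}$, step 3 follows. ∎

### 6.5. Proof of Theorem 1.3

Consider a fenced program with Gaussian data rows, means of norm at most one, and $\sigma\le\sigma_0$. Then $\mathbb E\max_j\|a_j\|^2\le4$. By Theorem 2.5(b), the program has clearance $\delta=10^{-4}\sigma/(d\sqrt L)\le d^{-3/2}$. We sharpen the other two steps of Section 6.4.

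*Step 1:* In every subprogram, $\mathbb E\log R\le C\log(n/\sigma)$.

*Step 2:* For $\Lambda=100n^3/\sigma$, we have $\mathbb EN(\infty)\le3\,\mathbb EN(\Lambda)+2$.

Theorem 2.4 then gives

$$\mathbb EN(\infty)\le C\,d^{5/4}\sigma^{-1/2}\sqrt L\,\log(n/\sigma).$$

After division by $7\sqrt L$, the lifted rows obey the Gaussian model with $\sigma/(7\sqrt L)$ in place of $\sigma$. This costs a factor $CL^{1/4}$.

By Lemma 5.3(iii), the event $\max_j\|a_j\|>2$ has probability at most $n^{-7d}$. The algorithm never takes more than $2n^{3(d+1)}\le n^{7d}$ pivots, so this event contributes at most one to the expectation.

Lemma 6.2 now gives the first term of the theorem when $\sigma\le\sigma_0$. For larger $\sigma$, the data are scaled so that the noise level equals $\sigma_0$, and the same bound gives the second term.

#### 6.5.1. Proof of step 1

Suppose the subprogram has $k\ge d$ data rows, since otherwise $R=1$. The centroid of their normals is Gaussian with covariance $\sigma^2I/k$. It is independent of the normals' deviations from the centroid. Conditioning on these deviations and applying Lemma 5.2 gives

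$$\mathbb P\{\rho\le t\}\le8d^{1/4}\sqrt n\,t/\sigma.$$

We also have $\mathbb E\beta\le C$. The claim follows from Lemma 4.1. ∎

#### 6.5.2. Proof of step 2

By Lemma 5.3(iii), the event $\|Z\|>4\sqrt L$ has probability at most $n^{-3d}$. It contributes at most one to $\mathbb EN(\infty)$. Condition on a value of $Z$ outside this event.

The directions of $Z+\lambda c$ trace an arc of a great circle. Let $\alpha_0$ be the part with $\lambda\le\Lambda$, and let $\alpha_1$ be the rest. The length $\theta$ of $\alpha_1$ is at most $2\|Z\|/\Lambda$. It is also at most the length of $\alpha_0$, because $\|Z\|\le\Lambda$. So a rotation $U$ by the angle $\theta$, in the plane of $Z$ and $c$, maps $\alpha_1$ into $\alpha_0$.

For an arc $\alpha$, let $F(\alpha)$ count the feasible bases whose cones meet $\alpha$. Rotating all normals by $U$ turns $F(\alpha_1)$ into $F(U\alpha_1)$, which is at most $F(\alpha_0)$.

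This rotation preserves the law of the fence and the covariance of the data. It moves the mean of the data matrix by at most $\theta\sqrt n\le\sigma/(10\sqrt{dL})$ in Frobenius norm. Lemma 5.3(iv) therefore gives

$$\mathbb E[F(\alpha_1)\mid Z]\le2\,\mathbb E[F(\alpha_0)\mid Z]+1.$$

Since $F(\alpha_0)=N(\Lambda)$ and $N(\infty)\le F(\alpha_0)+F(\alpha_1)$, step 2 follows. ∎

### 6.6. Proof of Theorem 2.6

Put $w=3/\phi\le1$. Let $\theta$ be uniform on $[0,2\pi)$, let $y$ be independent and uniform on $[0,w]$, and set $z=y-1/\sqrt2$. The rows are independent copies of

$$r=\tfrac13\Big(\sqrt{1-z^2}\cos\theta,\ \sqrt{1-z^2}\sin\theta,\ \sqrt2+z\Big),$$

and the objective is $c=(1,0)$.

We have $\|r\|\le1$. The vector $r$ is uniform on a belt that covers a fraction $w/2$ of a sphere of radius $1/3$. By Archimedes' theorem, every marginal of the uniform law on that sphere has density $3/2$ on its support. So the marginal densities of $r$ are at most $3/w=\phi$.

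Write $u(\theta)=(\cos\theta,\sin\theta)$. Constraint $j$ reads $\langle u(\theta_j),x\rangle\le g_j$, where

$$g_j^2=1+\frac{2y_j^2}{1-z_j^2}\in\big[1+2y_j^2,\ 1+4y_j^2\big].$$

Put $\epsilon=\sqrt{w/n}$, so that $\epsilon\le w$. Suppose $y_j\le\epsilon$, and suppose the point $g_ju(\theta_j)$ fails to satisfy another constraint $k$ strictly. Then $g_j\cos(\theta_k-\theta_j)\ge g_k\ge1$. This forces $y_k\le2\epsilon$, and the angle between $\theta_k$ and $\theta_j$ is at most $2\epsilon$.

Choose $T=\lfloor\pi/(10\epsilon)\rfloor$ nonoverlapping arcs of length $5\epsilon$ in $[\pi/4,3\pi/4]$. Call an arc *successful* if both of the following hold:

- exactly one row has $\theta_j$ in the arc and $y_j\le2\epsilon$;
- this row has $\theta_j$ in the middle fifth of the arc and $y_j\le\epsilon$.

By the previous paragraph, each successful arc yields an edge of the feasible set with outer normal in that arc.

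A row falls in the smaller of these two cells with probability $p=1/(2\pi n)$, and in the larger with probability $q\le2/n$. So an arc is successful with probability $p_1=np(1-q)^{n-1}$, which is bounded below by a positive constant. Two given arcs are both successful with probability

$$n(n-1)p^2(1-2q)^{n-2}\le p_1^2(1-q)^{-2}.$$

Since $T\asymp\sqrt{n\phi}$, Chebyshev's inequality shows that at least $p_1T/2$ arcs are successful, with probability tending to one as $n\to\infty$, uniformly in $\phi$. The same holds for the opposite range $[5\pi/4,7\pi/4]$. The feasible set is also bounded with probability tending to one.

Thus both the upper and the lower boundary chain between the leftmost and rightmost vertices have at least $c_1\sqrt{n\phi}$ edges. ∎
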